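\documentclass[10pt]{amsart}
\usepackage{amssymb}
\usepackage{geometry}
\newtheorem{proposition}{Proposition}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\newcommand{\E}{\mathbb E}
\newcommand{\R}{\mathbb R}
\newcommand{\HH}{\mathcal H}
\newcommand{\CC}{\mathcal C}
\newcommand{\OO}{\mathcal O}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\fp}{\operatorname{f.p.}}

\title[The Limit Law for Self-Intersections]{The Limit Law for Self-Intersections of Random Geodesics}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $N(T)$ count the self-intersections of a Liouville-random geodesic segment of length $T$ on a compact, negatively curved surface. Lalley proved that $(N(T)-\kappa T^2)/T$ has a limit distribution, leaving open whether it is nondegenerate and whether it is Gaussian. We show that the limit has the form $m+\sum\omega_j(Z_j^2-1)$ and that all moments converge. The positive and the negative coefficients are asymptotic to $\pm h/(2\pi^2j)$, where $h$ is the Liouville entropy. Hence the limit is never degenerate and never Gaussian, and it has a real-analytic density. In constant curvature we compute it exactly from the Laplace spectrum, and show that it also governs random closed geodesics.
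\end{abstract}

\maketitle

\section{The Limit Distribution of Self-intersection Counts}

Let $M$ be a closed, connected surface with a smooth metric of negative curvature. Draw a vector $u$ from the normalized Liouville measure $\nu$ on the unit tangent bundle $SM$, and follow its orbit $\gamma(t)=\phi_tu$ under the geodesic flow. The number $N(T)$ of transversal self-intersections up to time $T$ grows like $\kappa T^2$, where $\kappa=1/(\pi|M|)$ and $|M|$ is the area.\footnote{The constant is stated differently in \cite{L1,L2}. The value used here comes from \eqref{eq:PGP} below.} Lalley \cite{L1} studied the fluctuations after removing crossings at small angles by a smooth weight. He showed that the weighted count, centered and divided by $T$, converges in law to a weak limit of Gaussian quadratic forms. In \cite{L2} he proved convergence for $N(T)$ itself, and for random closed geodesics in constant curvature. Neither paper identifies the limit. For the Liouville-random geodesic they leave open whether it is Gaussian, and even whether it is a point mass, in which case $T$ would not be the true size of the fluctuations. See also the discussion in \cite{CL}.

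The purpose of this paper is to settle these questions. Negative curvature is more than is needed: \emph{from now on we assume only that the geodesic flow of $M$ is Anosov.} Let $\varphi$ be any smooth, even, $2\pi$-periodic real function. Define
\[
N_\varphi(T)=\sum\varphi(\theta),\qquad
\kappa_\varphi=\frac1{4\pi|M|}\int_0^{2\pi}\varphi(\theta)|\sin\theta|\,d\theta .
\]
The sum is over the pairs of times $0\le s<t\le T$ at which the geodesic crosses itself transversally, and $\theta$ is the angle between $\gamma(s)$ and $\gamma(t)$. For $\varphi\equiv1$ we drop the subscript. Throughout, $Z_1,Z_2,\dots$ are independent standard Gaussians, and $\Rightarrow$ denotes convergence in law.

\begin{theorem}\label{th:limit}
The intersection operator $A_\varphi$ of Definition~\ref{def:A} is self-adjoint and Hilbert--Schmidt. If $\omega_j$ are its eigenvalues, then for some constant $m_\varphi$,
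\[
\frac{N_\varphi(T)-\kappa_\varphi T^2}{T}\ \Longrightarrow\ \Psi_\varphi:=m_\varphi+\sum_j\omega_j(Z_j^2-1)
\]
as $T\to\infty$, and all moments converge.
\end{theorem}

List the positive eigenvalues as $\omega_1^+\ge\omega_2^+\ge\cdots$ and the negative ones as $-\omega_1^-\le-\omega_2^-\le\cdots$, padding with zeros if necessary. Let $h>0$ be the entropy of the flow with respect to $\nu$.

\begin{theorem}\label{th:weyl}
For each choice of sign,
\begin{equation}\label{eq:weyl}
\lim_{j\to\infty}j\,\omega_j^\pm=\frac h{2\pi^2}\max\bigl(|\varphi(0)|,|\varphi(\pi)|\bigr).
\end{equation}
If this limit is positive, then $\Psi_\varphi$ has a real-analytic density. If it is positive or if $\kappa_\varphi\ne0$, then $\Psi_\varphi$ is neither a point mass nor Gaussian. For the unweighted count,
\begin{equation}\label{eq:char}
\log|\E e^{iz\Psi}|\sim-\frac{h}{2\pi}|z|\qquad(z\to\pm\infty).
\end{equation}
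\end{theorem}

Thus the variance of $N_\varphi(T)$ is asymptotic to a positive multiple of $T^2$ for every nonnegative $\varphi\not\equiv0$. This includes $\varphi\equiv1$ and all the weights of \cite{L1}. Formula \eqref{eq:char} shows that the law of $\Psi$ determines the entropy. In constant curvature the law can be written down completely.

\begin{theorem}\label{th:hyp}
Let $M$ be orientable, of genus $g$ and curvature $-1$, so that $\kappa=1/(4\pi^2(g-1))$. Let $\lambda_1\le\lambda_2\le\cdots$ be its positive Laplace eigenvalues and $Z_M$ its Selberg zeta function. Then
\[
\Psi\overset{\mathcal D}=\kappa\Bigl(\frac{Z_M''(1)}{Z_M'(1)}-2\Bigr)
+2\kappa\sum_{j\ge1}\frac{Z_j^2-1}{\lambda_j}
-2\kappa\sum_{k=2,4,6,\dots}\frac{\chi^2_{d_k}-d_k}{k(k-1)},
\]
where $d_k=(2k-1)(2g-2)$, the variable $\chi^2_d$ is chi-squared with $d$ degrees of freedom, and all summands are independent. In particular,
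\begin{equation}\label{eq:var}
\lim_{T\to\infty}\frac{\operatorname{Var}N(T)}{T^2}=\frac\kappa3+8\kappa^2\sum_{j\ge1}\lambda_j^{-2}.
\end{equation}
Two such surfaces have the same limit law if and only if they are isospectral.
\end{theorem}

The last theorem identifies the limit in \cite[Theorem 1.3(A)]{L2}.

\begin{theorem}\label{th:closed}
Let $M$ be as in Theorem~\ref{th:hyp}. Choose $\gamma$ uniformly among the primitive closed geodesics of length at most $L$. Let $\ell$ be its length and $N(\gamma)$ its self-intersection number. As $L\to\infty$,
\[
\frac{N(\gamma)-\kappa\ell^2}{\ell}\Longrightarrow\Psi,\qquad
\frac{N(\gamma)-\kappa L^2}{L}\Longrightarrow\Psi-2\kappa\mathcal E,
\]
where $\mathcal E$ is a unit exponential variable independent of $\Psi$.
\end{theorem}

The intersection operator is constructed in section~\ref{sec:op}, and Theorem~\ref{th:limit} is proved in section~\ref{sec:conv}. The smoothed kernel and its approximation by sums of products come from \cite{L1}; the new step is a moment bound for crossings at small angles. Theorem~\ref{th:weyl} is proved in section~\ref{sec:weyl}, by showing that the intersection kernel acts on invariant distributions as a pseudodifferential operator of order $-2$. There we use Guillarmou's operator $\Pi$, and his method \cite{G} of discarding long times by means of the wave front set computed in \cite{DZ}. Theorems~\ref{th:hyp} and~\ref{th:closed} are proved in section~\ref{sec:hyp}. The diagonalization of the variance form by irreducible representations, which is used there, is known; see \cite{LRS}. An intersection kernel was expanded spectrally in \cite{JS} to prove equidistribution on the modular surface. The negative sign of the term $k=2$ is in keeping with Bonahon's description \cite{B} of the Weil--Petersson metric by the intersection form.

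\section{Intersection Operator}\label{sec:op}

We write $X$ for the generator of the flow, $\langle\cdot,\cdot\rangle$ for the pairing of $L^2(\nu)$, and $H^s$ for the Sobolev spaces of $SM$. Rotation of the fibers by $\theta$ is $R_\theta$, and its generator is $V$. These need a local orientation, but no result below depends on its choice. The flip $u\mapsto-u$, and its action on functions and covectors, is denoted by $F$. The positive constants $C$ and $a$ may change from line to line.

\subsection{Mixing and the variance form}
We use two known facts about the flow.

\smallskip
(F1) \emph{Exponential mixing of all orders} (\cite{D1,Li}, together with \cite[Theorem 2]{D2}). For each $r\ge2$ there are $C,a,l$ such that
\[
\Bigl|\E\prod_{i=1}^rf_i(\gamma(t_i))-\prod_{i=1}^r\int f_i\,d\nu\Bigr|
\le Ce^{-a\min_{i\ne j}|t_i-t_j|}\prod_{i=1}^r\|f_i\|_{C^l}.
\]

(F2) \emph{The central limit theorem} \cite{R}. If $f$ is H\"older continuous with mean zero, then $I_T(f):=T^{-1/2}\int_0^Tf(\gamma(t))\,dt$ converges in law to a centered Gaussian of variance $\int_\R\langle f\circ\phi_t,f\rangle\,dt$. If this variance is zero, then $f$ integrates to zero over every closed orbit.

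\smallskip
The next lemma follows from (F1) by a standard clustering argument; compare \cite{BG}.

\begin{lemma}\label{lem:isolated}
For each $r\ge2$ there are $C,a,l$ with the following property. If $\int f_1\,d\nu=0$ and $|t_i-t_1|\ge L>0$ for all $i\ge2$, then $|\E\prod_if_i(\gamma(t_i))|\le Ce^{-aL}\prod_i\|f_i\|_{C^l}$.
\end{lemma}

\begin{proof}
Fix a small $\beta>0$. One of the $r$ intervals $(\beta^{j+1}L,\beta^jL]$, $1\le j\le r$, contains none of the $r-1$ gaps between consecutive times. Cut the times into clusters at the gaps exceeding $\beta^jL$. Then $t_1$ forms a cluster by itself. The product over a cluster is a function of $\gamma$ at a single time, with $C^l$ norm at most $Ce^{C\beta^{j+1}L}$ times the product of the norms of its factors. Now (F1) gives the factor $Ce^{(C\beta-a)\beta^jL}$, which suffices when $C\beta<a/2$.
\end{proof}

To apply these estimates to kernels, let $e_0=1,e_1,e_2,\dots$ be a real orthonormal basis of Laplace eigenfunctions on $SM$. The eigenvalues and the $C^l$ norms grow polynomially. So for each $l$ there is an $l'$ such that every smooth kernel $q=\sum q_{ij}e_i\otimes e_j$ satisfies
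\begin{equation}\label{eq:expand}
\sum_{i,j}|q_{ij}|\,\|e_i\|_{C^l}\|e_j\|_{C^l}\le C\|q\|_{C^{l'}}.
\end{equation}
A symmetric kernel is \emph{centered} if it has mean zero in each variable. In that case only $i,j\ge1$ occur.

Interpolate between the case $r=2$ of (F1) and the Cauchy--Schwarz inequality. This shows that correlations of $H^s$ functions decay exponentially, for every $s>0$. Hence the operator
\[
\Pi f=\int_\R\Bigl(f\circ\phi_t-\int f\,d\nu\Bigr)dt
\]
of \cite{G} is bounded from $H^s$ to $H^{-s}$. Let $\HH$ be the Hilbert space obtained from $C^\infty(SM)$ and the nonnegative form $\langle\Pi f,f\rangle$ by dividing out null vectors and completing. We complexify $\HH$ when convenient. The map $f\mapsto[f]$ extends to a bounded map $H^s\to\HH$. Call its adjoint $J:\HH\to H^{-s}$, so that
\[
J^*f=[f],\qquad JJ^*=\Pi .
\]
Since $[1]=0$ and $[f\circ\phi_t]=[f]$, the range of $J$ consists of flow-invariant distributions of mean zero. The flip induces a unitary involution of $\HH$. We write $\HH_1$ and $\HH_{-1}$ for its eigenspaces.

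\subsection{The kernel}
Let $\delta>0$ be small compared with the injectivity radius. Let $p$ be a smooth, even probability density supported in $[-\delta,\delta]$. Following \cite{L1}, put
\[
K(u,v)=p(s)p(t)\varphi(\theta)
\]
if the geodesics through $u$ and $v$ cross transversally at times $s,t\in[-\delta,\delta]$ and at angle $\theta$. Put $K(u,v)=0$ otherwise. There is at most one such crossing, so the map $(s,\theta,t)\mapsto v=\phi_{-t}R_\theta\phi_su$ is injective where $\sin\theta\ne0$. At $t=0$ its partial derivatives are $\cos\theta\,X\pm\sin\theta\,[X,V]$, $V$ and $-X$. The flow preserves $\nu$, and therefore
\[
d\nu(v)=c\,|\sin\theta|\,ds\,d\theta\,dt,\qquad c=\frac1{2\pi|M|}.
\]
Consequently the integral operator with kernel $K$ factors as
\begin{equation}\label{eq:PGP}
K=PGP,\qquad Pf=\int p(t)\,f\circ\phi_t\,dt,\qquad
Gf=c\int_0^{2\pi}\varphi(\theta)|\sin\theta|\,f\circ R_\theta\,d\theta .
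\end{equation}
In particular $K1=2\kappa_\varphi$, and $K$ commutes with $F$.

Take a smooth $\chi\ge0$, supported in $[1/2,2]$, with $\sum_{k\ge0}\chi(2^kx)=1$ for $0<x\le1$. Let $K_k$ be the kernel with weight $\varphi(\theta)\chi(2^k|\sin\theta|)$, so that $K=\sum_kK_k$. Each $K_k$ is smooth, and
\begin{equation}\label{eq:Kk}
\|K_k\|_\infty\le C,\qquad\|K_k\|_{C^l}\le C_l2^{C_lk},\qquad\|K_k\|_{L^2\to L^2}\le C4^{-k}.
\end{equation}
The second bound holds because the Jacobian above is at least $c2^{-k-1}$ on the support of $K_k$. The third follows from \eqref{eq:PGP}.

\subsection{The operator}
Interpolation between the last two bounds in \eqref{eq:Kk} shows that, for small $s>0$, the series $\sum K_k$ converges in the norm of operators $H^{-s}\to H^s$.

\begin{definition}\label{def:A}
The \emph{intersection operator} is the bounded self-adjoint operator $A_\varphi=\frac12J^*KJ$ on $\HH$. It is the sum of the operators $A_k=\frac12J^*K_kJ$.
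\end{definition}

These operators do not depend on $p$ or $\delta$. Indeed, suppose that $P'$ comes from another density. Then $PJ=P'J=J$ and $PP'=P'P$, so
\[
J^*PGPJ=J^*P'PGPP'J=J^*P'GP'J .
\]

\section{Weak Convergence and Moments}\label{sec:conv}

\subsection{Crossings at small angles}

\begin{lemma}\label{lem:rare}
For all $k\ge0$ and all $\tau\in\R$, the event $K_k(\gamma(0),\gamma(\tau))\ne0$ has probability at most $C2^{-ak}$.
\end{lemma}

\begin{proof}
We may assume that $\tau\ge0$ and that $k$ is large. Fix a small $\beta>0$.

Suppose first that $\tau\le\beta k$. On the event in question there are $w=\gamma(s)$, with $|s|\le\delta$, and $\tau'$, with $|\tau'-\tau|\le2\delta$, such that $w$ and $\phi_{\tau'}w$ form a transversal crossing with $|\sin\theta|\le2^{1-k}$. In particular $\tau'$ exceeds the injectivity radius, and $\phi_{\tau'}w$ is within $C2^{-k}$ of $w$ or of $-w$.

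In the second case, apply $\phi_{-\tau'/2}$. This shows that $\phi_{\tau'/2}w$ is within $Ce^{C\tau}2^{-k}$ of its own negative, which is impossible for small $\beta$ and large $k$. In the first case, the Anosov closing lemma places $w$, and hence $\gamma(0)$, within $C2^{-k}$ of a closed orbit of length at most $\tau+1$. These orbits have total length at most $Ce^{C\tau}$. So the probability is at most $Ce^{C\beta k}4^{-k}\le C2^{-k}$, for small $\beta$.

Suppose now that $\tau>\beta k$. The support of $K_k$ lies within $C2^{-k}$ of the set $\{(u,\pm\phi_tu):|t|\le2\delta\}$, which has codimension two. Let $\varepsilon=2^{-\beta'k}$, with $0<\beta'<1$. There is a smooth $q\ge0$, at least $1$ on the support of $K_k$, with $\iint q\le C\varepsilon^2$ and $\|q\|_{C^{l'}}\le C\varepsilon^{-l'}$. By (F1) and \eqref{eq:expand},
\[
\E q(\gamma(0),\gamma(\tau))\le C\varepsilon^2+C\varepsilon^{-l'}e^{-a\beta k}.
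\]
This is exponentially small in $k$ if $\beta'$ is small enough.
\end{proof}

Subtracting the constant $K_k1=O(4^{-k})$ from $K_k$ gives a centered kernel $\tilde K_k$. Set
\[
Y_{k,T}=\frac1{2T}\iint_{[0,T]^2}\tilde K_k(\gamma(s),\gamma(t))\,ds\,dt .
\]

\begin{proposition}\label{prop:moments}
For each even $n\ge2$ there are $C,a>0$ such that $\E Y_{k,T}^n\le C2^{-ak}$ for all $k\ge0$ and $T\ge1$.
\end{proposition}

\begin{proof}
The quantity $(2T)^n\E Y_{k,T}^n$ is the integral over $[0,T]^{2n}$ of
\[
\E\prod_{i=1}^n\tilde K_k(\gamma(t_{2i-1}),\gamma(t_{2i})).
\]
Lemma~\ref{lem:rare}, applied to one factor, bounds this expectation by $C2^{-ak}$ in absolute value. Let $D=\max_i\min_{j\ne i}|t_i-t_j|$. Expanding every factor by \eqref{eq:expand}, and using Lemma~\ref{lem:isolated} and \eqref{eq:Kk}, gives the second bound $C2^{Ck}e^{-aD}$.

For $L\ge1$ the set $\{D\le L\}$ has volume at most $CT^nL^n$. This is clear if $L\ge T$. If $L<T$, join two indices when their times differ by at most $L$. No index is isolated, so the graph has $r\le n$ components. A given graph accounts for volume at most $CT^rL^{2n-r}\le CT^nL^n$. Summing over the sets $\{L-1\le D\le L\}$ yields
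\[
\E Y_{k,T}^n\le C\sum_{L=1}^\infty L^n\min\bigl(2^{-ak},2^{Ck}e^{-aL}\bigr)\le C(k+1)^{n+1}2^{-ak}.\qedhere
\]
\end{proof}

\subsection{Proof of Theorem~\ref{th:limit}}
Let $\mathcal W$ be the centered Gaussian process indexed by $\HH$ whose covariance is the inner product. Fix $k$ and write $\frac12\tilde K_k=\sum_{i,j\ge1}q_{ij}e_i\otimes e_j$. Then
\[
Y_{k,T}=\sum q_{ij}I_T(e_i)I_T(e_j),\qquad A_k=\sum q_{ij}[e_i]\otimes[e_j].
\]
By (F1), $\|I_T(e_i)\|_{L^2}\le C\|e_i\|_{C^l}$. So by \eqref{eq:expand} the first series converges in $L^1$, uniformly in $T$, and the second converges in trace norm. From (F2) and the Cram\'er--Wold device we obtain, jointly for any finite set of $k$,
\[
Y_{k,T}\Longrightarrow\sum q_{ij}\mathcal W([e_i])\mathcal W([e_j])=\operatorname{tr}A_k+\mathcal W_2(A_k).
\]
Here $\mathcal W_2$ is the double Wiener integral. Recall that $\mathcal W_2(S)$ is linear in the self-adjoint Hilbert--Schmidt operator $S$. It has the law of $\sum s_j(Z_j^2-1)$, where $s_j$ are the eigenvalues of $S$. Fatou's lemma and Proposition~\ref{prop:moments} give
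\[
(\operatorname{tr}A_k)^2+2\|A_k\|_{\rm HS}^2\le C2^{-ak}.
\]
Thus $A_\varphi$ is Hilbert--Schmidt, and the series $m_\varphi:=\sum_k\operatorname{tr}A_k$ converges. By Proposition~\ref{prop:moments} again, $\sum_kY_{k,T}$ is bounded in every $L^n$ and converges in law to $m_\varphi+\mathcal W_2(A_\varphi)$. This limit has the law of $\Psi_\varphi$ and does not depend on $\delta$.

It remains to compare $\sum_kY_{k,T}$ with $Y_T:=(N_\varphi(T)-\kappa_\varphi T^2)/T$. Put $w=p*\mathbf 1_{[0,T]}$. By the definition of $K$,
\[
\kappa_\varphi T^2+T\sum_kY_{k,T}=\frac12\iint_{[0,T]^2}K(\gamma(s),\gamma(t))\,ds\,dt
=\sum_{\text{crossings }s<t}w(s)w(t)\varphi(\theta).
\]
This differs from $N_\varphi(T)$ by at most $\|\varphi\|_\infty$ times the number of crossings with one time within $\delta$ of $\{0,T\}$ and the other in $[-\delta,T+\delta]$.

Two unit segments cross a bounded number of times, so this number is always at most $CT$, with $C$ independent of $\delta$. Its mean is at most $C\delta T$. Indeed, by stationarity, the expected number of crossings with $s$ in an interval $I$ and $|t-s|\le T+2$ is proportional to $|I|$, and it is at most $CT$ when $|I|=1$. Hence
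\[
\Bigl\|Y_T-\sum_kY_{k,T}\Bigr\|_{L^n}\le C\delta^{1/n}\qquad(T\ge1).
\]
Since $\delta$ is arbitrary, $Y_T\Rightarrow\Psi_\varphi$. Since $Y_T$ is bounded in every $L^n$, the moments converge. \qed

\smallskip
The proof also gives the following approximation, needed in section~\ref{ssec:closed}. For each $\eta>0$ there is a quadratic form $q$ in finitely many variables such that
\begin{equation}\label{eq:finite}
\sup_{T\ge1}\E\bigl|Y_T-q(I_T(e_1),\dots,I_T(e_r))\bigr|<\eta .
\end{equation}

\subsection{Localized counts}
For $f\in C^\infty(M)$, let $N_{\varphi;f}(T)$ be the count in which a crossing at the point $x$ has weight $f(x)\varphi(\theta)$. Let $\bar f$ be the mean of $f$. The localized theorems of \cite{L1,L2} are stated for $f$ of small support. That restriction can be dropped.

\begin{corollary}
If $\kappa_\varphi\ne0$ and $f$ is not constant, then $T^{-3/2}(N_{\varphi;f}(T)-\kappa_\varphi\bar fT^2)$ converges in law to a centered Gaussian of variance $4\kappa_\varphi^2\langle\Pi f,f\rangle>0$.
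\end{corollary}

\begin{proof}
The kernel is now $PfGP$, which maps $1$ to $2\kappa_\varphi Pf$. Center its dyadic pieces by subtracting $K_k1(u)+K_k1(v)-\int K_k1\,d\nu$, which is uniformly $O(4^{-k})$. Proposition~\ref{prop:moments} and the boundary estimate hold with the same proofs. They give
\[
N_{\varphi;f}(T)-\kappa_\varphi\bar fT^2=2\kappa_\varphi T^{3/2}I_T(f-\bar f)+O_{L^2}(T).
\]
Now apply (F2). The variance is positive because a smooth function on $M$ that integrates to zero over all closed geodesics vanishes identically \cite{DS}.
\end{proof}

\section{Eigenvalue Asymptotics}\label{sec:weyl}

\subsection{Orbits of covectors}
Let $\Phi_t\xi=\xi\circ d\phi_{-t}$ be the lift of the flow to $T^*SM$, and let $\CC=\{\xi\ne0:\xi(X)=0\}$. For $\xi\in\CC$, the function
\[
y_\xi(t)=(\Phi_t\xi)(V)
\]
solves the Jacobi equation along the geodesic under $\xi$. Its initial data are $\xi(V)$ and $\xi([X,V])$.

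Because the flow is Anosov, the Jacobi equation has positive solutions $y_u,y_s$, equal to $1$ at time $0$, which respectively grow and decay at a uniform exponential rate \cite{E,K}. Their Wronskian $W=y_u'(0)-y_s'(0)$ is a positive continuous function on $SM$. By Pesin's formula, $\int W\,d\nu=2h$. Write
\[
y_\xi=\alpha y_u+\beta y_s,\qquad Q(\xi)=\alpha\beta W .
\]
Then $|\xi|\asymp|\alpha|+|\beta|$, and $Q$ is invariant under $\Phi_t$ and $F$. Put $E_u^*=\{\beta=0\}$, $E_s^*=\{\alpha=0\}$ and $\CC^\circ=\{\alpha\beta\ne0\}$.

Along the flow, $\log|\alpha/\beta|$ has derivative $W>0$. Also $\phi_tu$ never equals $-u$. So the group generated by $\Phi_t$ and $F$ acts freely, properly and cocompactly on the space of rays in $\CC^\circ$. The quotient $\OO$ of $\CC^\circ$ by this group is thus a smooth four-dimensional cone with compact base.

If $\Sigma$ is a disc transverse to $X$, restriction identifies $\CC|_\Sigma$ with $T^*\Sigma\setminus0$. This gives local charts on $\OO$. The symplectic volumes in these charts agree, and they define a measure $\vol$ on $\OO$.

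\begin{lemma}\label{lem:vol}
For $x>0$ and each sign, $\vol\{0<\pm Q<x\}=2\pi|M|\,hx$.
\end{lemma}

\begin{proof}
The frame $X,V,[X,V]$ has unit Riemannian volume. So on $\CC^\circ$,
\[
dt\,d\!\vol=2\pi|M|\,d\nu\,dy_\xi(0)\,dy_\xi'(0).
\]
Put $\ell=\log|\alpha/\beta|$. In each quadrant of the $(\alpha,\beta)$ plane, $dy_\xi(0)\,dy_\xi'(0)=W\,d\alpha\,d\beta=\frac12\,dQ\,d\ell$. Each sign of $Q$ occupies two quadrants.

The function $Wp(\ell)$ has integral $1$ along each orbit of $\Phi_t$. Its integral over $\{0<\pm Q<x\}\subset\CC^\circ$ is $2\pi|M|\,x\int W\,d\nu=4\pi|M|\,hx$. Passing to the quotient by $F$ halves this number.
\end{proof}

\subsection{A Weyl law on $\HH$}
For a compact self-adjoint $S$, let $n_\pm(x,S)$ be the number of eigenvalues of $\pm S$ exceeding $x$. Set
\[
\Delta(S)=\limsup_{x\downarrow0}x\bigl(n_+(x,S)+n_-(x,S)\bigr).
\]
Call an operator \emph{negligible} if its singular values are $o(1/j)$, and write $S\equiv S'$ if $S-S'$ is negligible. The min-max inequality $n_\pm(x+x',S+S')\le n_\pm(x,S)+n_\pm(x',S')$ implies the following stability property.

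\smallskip
(S) Adding $S'$ to $S$ changes the upper and the lower limit of $(x\,n_\pm(x,S))^{1/2}$, as $x\downarrow0$, by at most $\Delta(S')^{1/2}$.

\smallskip
We need two further known results. All pseudodifferential operators below are classical.

\smallskip
(F3) (Birman--Solomyak \cite{BS}.) Let $D$ be a self-adjoint pseudodifferential operator of order $-2$ on a surface, with compactly supported kernel and principal symbol $d$. Then $x\,n_\pm(x,D)$ tends to $(2\pi)^{-2}$ times the symplectic volume of $\{\pm d>1\}$.

\smallskip
(F4) (Dyatlov--Zworski \cite[Proposition 3.3]{DZ}; see also \cite[section 2]{G}.) Let $\mathcal Rf=\int_0^\infty(f\circ\phi_{-t}-\int f\,d\nu)\,dt$, the regular part of the resolvent at zero. Its wave front relation is contained in the union of the diagonal, the set $\{(\Phi_t\xi,\xi):t\ge0,\ \xi\in\CC\}$, and $E_u^*\times E_s^*$ (with zero sections included).

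\smallskip
Fix $\varsigma\in\{1,-1\}$ and let $J_\varsigma$ be the restriction of $J$ to $\HH_\varsigma$. Thus $J_\varsigma J_\varsigma^*=\frac12\Pi(1+\varsigma F)$. By a \emph{symbol} we mean a smooth real function $b$ on $\CC$, homogeneous of degree $-2$. Given a symbol $b$, choose a self-adjoint pseudodifferential operator $B$ of order $-2$ on $SM$ whose principal symbol restricts to $b$. Define
\[
S(b)=J_\varsigma^*BJ_\varsigma,\qquad
\bar b=\frac12\int_\R(b+b\circ F)\circ\Phi_t\,dt .
\]
The integral converges locally uniformly on $\CC^\circ$, so $\bar b$ is a continuous function on $\OO$. Call $b$ \emph{interior} if it vanishes near $E_u^*\cup E_s^*$.

\begin{lemma}\label{lem:calc}
If $B$ has order $-3$, then $J^*BJ$ is negligible. For every symbol $b$, the operator $S(b)$ is compact and is well defined modulo negligible operators. Moreover:
\begin{itemize}
\item[(a)] $S(b\circ\Phi_t)\equiv S(b)\equiv S(b\circ F)$;
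\item[(b)] if $b>0$, then $S(b)$ is nonnegative modulo negligible operators;
\item[(c)] if $b$ is interior and $\bar b=0$, then $S(b)\equiv0$.
\end{itemize}
\end{lemma}

\begin{proof}
In a flow box, an invariant distribution depends only on the two transversal variables. Its local Sobolev norms are equivalent to those taken in these variables. So for $0<\varepsilon<s$, the map $J:\HH\to H^{-s}$ factors through finitely many copies of the inclusion $H^{-\varepsilon}\subset H^{-s}$ on a two-dimensional torus. Its singular values are therefore $O(j^{-(s-\varepsilon)/2})$. If $B$ has order $-2s$, it follows that $J^*BJ$ has singular values $O(j^{-s+\varepsilon})$. This gives compactness for order $-2$ and negligibility for order $-3$.

A principal symbol that vanishes on $\CC$ is divisible by $\xi(X)$. The operator is then $B'X$ modulo order $-3$, and $XJ=0$. Hence $S(b)$ is well defined.

For (a), conjugate $B$ by the flow or by the flip. For (b), extend $b$ to a positive principal symbol and take $B=B_1^*B_1$. For (c), consider
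\[
b_1=-\int_0^\infty(b+b\circ F)\circ\Phi_t\,dt
\]
on $\CC^\circ$. It vanishes where $|\log|\alpha/\beta||$ is large, because $\bar b=0$. So it extends by zero to a symbol, whose derivative along $\Phi_t$ is $b+b\circ F$. If $B_1$ has symbol $b_1$, then $2S(b)\equiv J_\varsigma^*[X,B_1]J_\varsigma=0$.
\end{proof}

\begin{proposition}\label{prop:weyl}
For every symbol $b$,
\[
\lim_{x\downarrow0}x\,n_\pm(x,S(b))=(2\pi)^{-2}\vol\{\pm\bar b>1\}.
\]
\end{proposition}

\begin{proof}
For $f$ on $\OO$ homogeneous of degree $-2$, put $\|f\|=(2\pi)^{-2}\vol\{|f|>1\}$. Integration along rays shows that this is an $L^1$ norm on the compact base of $\OO$. The asserted limits are the norms of the positive and negative parts of $\bar b$. They are therefore continuous in $\bar b$ for this norm.

Choose small transversal discs $\Sigma_1,\dots,\Sigma_r$ and open cones $\Omega_i\subset\CC^\circ|_{\Sigma_i}$ that project injectively to $\OO$, with images $\OO_i$ covering $\OO$. Call $f$ \emph{simple} if $f=\sum f_i$, where the $f_i$ are smooth and homogeneous of degree $-2$, and their supports are pairwise disjoint and contained in the respective $\OO_i$.

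\smallskip
\emph{Step 1: $b$ is interior and $\bar b=\sum f_i$ is simple.}
Lift $f_i$ to $\Omega_i$. Let $D_i$ be a self-adjoint pseudodifferential operator on $\Sigma_i$ with principal symbol $f_i$, microsupported in the support of $f_i$. Let $\Lambda_i$ have order $0$ and equal the identity microlocally near that support. Choose the $\Lambda_i$ so that their microsupports lie in the $\Omega_i$ and have disjoint images in $\OO$. Take all kernels compactly supported.

Give $\Sigma_i$ the measure $d\sigma$ with $d\nu=dt\,d\sigma$. Define $E_iv(\phi_tz)=p(t)v(z)$ on the flow box over $\Sigma_i$, and extend by zero. Then $E_i^*$ restricts an invariant distribution to $\Sigma_i$. Assemble these into operators $D,\Lambda,E$ on the disjoint union $\Sigma$ of the discs.

Use flow box coordinates $(t,z)$, with dual variables $(\tau,\zeta)$. Multiply the full symbol of $D_i$ by $p(t)$ and by a cutoff in $\tau/(1+|\zeta|^2)^{1/2}$ that equals $1$ near $0$. The resulting operator on $SM$ has order $-2$, and it acts on invariant distributions as $E_iD_iE_i^*$, up to smoothing. Its symbol is interior, with orbit average $f_i/2$. By Lemma~\ref{lem:calc}(c),
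\[
S(b)\equiv2J_\varsigma^*EDE^*J_\varsigma\equiv U^*DU,\qquad U=\sqrt2\,\Lambda E^*J_\varsigma .
\]
We claim that
\begin{equation}\label{eq:UU}
UU^*=\Lambda E^*\Pi(1+\varsigma F)E\Lambda^*=\Lambda\Lambda^*+\text{a smoothing operator}.
\end{equation}
Write $e^{tX}v=v\circ\phi_t$. Up to a smoothing operator of rank one,
\[
\Pi=\int_{-L}^Le^{tX}\,dt+e^{-LX}\mathcal R+\mathcal R^*e^{LX}.
\]
The operators $E\Lambda^*$ and $FE\Lambda^*$ produce wave front sets in a fixed cone $\mathcal V\subset\CC^\circ$ with compact base. By properness we can choose $L$ so that $\Phi_t\mathcal V\cap\mathcal V=\emptyset$ for $|t|\ge L$. By (F4) and the composition rule for wave front sets, the last two terms of $\Pi$ then contribute smoothing operators to \eqref{eq:UU}.

The first term contributes finitely many operators $\Lambda_jO\Lambda_i^*$. Each $O$ is a pullback by a flow holonomy between the discs, possibly composed with the flip, times a smooth function. For the trivial holonomy of each disc that function is $(\int p)^2=1$, and these terms add up to $\Lambda\Lambda^*$. No other term connects the microsupport of $\Lambda_i$ with that of $\Lambda_j$. For $i\ne j$ the reason is that their images in $\OO$ are disjoint. For $i=j$ the reason is that $\Omega_i$ projects injectively and the group acts freely. This proves \eqref{eq:UU}.

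By \eqref{eq:UU}, $U$ is bounded from $\HH_\varsigma$ to $L^2(\Sigma)$. Put $\Theta=(UU^*)^{1/2}$. By polar decomposition, $U^*DU$ and $\Theta D\Theta$ have the same nonzero eigenvalues. The operator $(\Theta^2-1)D$ is smoothing, so $(\Theta-1)D=(\Theta+1)^{-1}(\Theta^2-1)D$ is negligible. Hence $\Theta D\Theta\equiv D$, and (F3) gives the result.

\smallskip
\emph{Step 2: $b$ is interior.}
A partition of unity writes any smooth homogeneous $f$ on $\OO$ as a sum of $r$ simple functions, each of norm at most $\|f\|$. The construction in Step 1 shows that every simple function is the orbit average of an interior symbol. So Step 1, Lemma~\ref{lem:calc}(c) and (S) give
\begin{equation}\label{eq:interior}
\Delta(S(b))\le C\|\bar b\|
\end{equation}
for all interior $b$, with $C$ depending only on $r$.

Simple functions are dense for the norm $\|\cdot\|$. To see this, partition $\OO$ into measurable cones contained in the $\OO_i$, approximate them from inside by cones with compact base, and use cutoffs with disjoint supports. Now approximate $\bar b$ by simple functions, and apply \eqref{eq:interior} and (S) to the difference.

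\smallskip
\emph{Step 3: general $b$.}
Let $b_0=|\xi|^{-2}$. We claim that for each $\varepsilon>0$ there are symbols $b',b''$ with
\begin{equation}\label{eq:split}
S(b)\equiv S(b')+S(b''),\qquad\bar b=\bar b'+\bar b'',\qquad b'\text{ interior},\qquad|b''|\le\varepsilon b_0 .
\end{equation}
Take cutoffs $\chi_u,\chi_s$, homogeneous of degree $0$ and with disjoint supports, equal to $1$ near $E_u^*$ and $E_s^*$ respectively. Set
\[
b_u=(\chi_ub)\circ\Phi_t,\qquad b_s=(\chi_sb)\circ\Phi_{-t},\qquad b''=\chi_ub_u+\chi_sb_s,
\]
\[
b'=(1-\chi_u-\chi_s)b+(1-\chi_u)b_u+(1-\chi_s)b_s .
\]
The two identities in \eqref{eq:split} follow from Lemma~\ref{lem:calc}(a) and the definition of $\bar b$. The symbol $b'$ is interior, because $b_u$ vanishes near $E_s^*$ and $b_s$ vanishes near $E_u^*$. On the support of $\chi_u$ we have $|\Phi_t\xi|\ge C^{-1}e^{at}|\xi|$ for $t\ge0$, and the same holds for $\Phi_{-t}$ on the support of $\chi_s$. So $|b''|\le Ce^{-2at}b_0$, and \eqref{eq:split} holds for large $t$.

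Apply \eqref{eq:split} to $b_0$ itself, with $\varepsilon=1/4$. By Lemma~\ref{lem:calc}(b), $0\le S(b_0)\le2S(b_0')$ modulo negligible operators. Thus $\Delta(S(b_0))<\infty$ by Step 2. For general $b$, the same lemma gives $\pm S(b'')\le2\varepsilon S(b_0)$ modulo negligible operators, so $\Delta(S(b''))\le C\varepsilon$. Also $\|\bar b''\|\le\varepsilon\|\bar b_0\|$. Apply Step 2 to $b'$, use (S), and let $\varepsilon\to0$.
\end{proof}

\subsection{The symbol of the intersection operator}

\begin{lemma}\label{lem:symbol}
On $\HH_\varsigma$ we have $A_\varphi\equiv S(b)$ for a symbol $b$ with $\bar b=-c\,(\varphi(0)+\varsigma\varphi(\pi))/Q$.
\end{lemma}

\begin{proof}
Let $\chi_0$ be an even cutoff of small support, equal to $1$ near $\theta=0$. Angles away from $0$ and $\pi$ contribute a smooth kernel to $K$, and hence a negligible operator to $A_\varphi$. For angles near $\pi$, use $R_{\theta+\pi}=R_\theta F$ in \eqref{eq:PGP}. This shows that on $\HH_\varsigma$ we may replace $\varphi$ by
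\[
\psi(\theta)=\chi_0(\theta)\bigl(\varphi(\theta)+\varsigma\varphi(\theta+\pi)\bigr).
\]
Let $K_\psi$ be the corresponding kernel, and define
\[
Bf(u)=\frac c2\iiint p(s)p(\tau)\psi(\theta)|\sin\theta|\,f(\phi_{-s-\tau\theta}R_\theta\phi_su)\,ds\,d\tau\,d\theta .
\]
For an invariant distribution $f$, the final flow $\phi_{-s-\tau\theta}$ has no effect. Comparison with \eqref{eq:PGP} therefore gives $BJ=\frac12K_\psi J$.

The advantage of $B$ is that its kernel is singular only on the diagonal. In local coordinates,
\[
z:=\phi_{-s-\tau\theta}R_\theta\phi_su-u=\theta\,\mathcal Y(u,s,\tau,\theta),\qquad
\mathcal Y|_{\theta=0}=d\phi_{-s}V-\tau X,
\]
with $\mathcal Y$ smooth. At $\theta=0$ the vectors $\mathcal Y$, $\partial_s\mathcal Y=d\phi_{-s}[X,V]$ and $\partial_\tau\mathcal Y=-X$ are linearly independent. So $(\theta,s,\tau)$ are smooth local polar coordinates for $z$, with signed radius $\theta$. In particular $dz$ is a smooth positive multiple of $\theta^2\,d\theta\,ds\,d\tau$.

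The kernel of $B$ is thus $|z|^{-1}$ times a smooth function of $(u,|z|,z/|z|)$. Taylor expansion in $|z|$ produces homogeneous terms of degrees $-1,0,1,\dots$. Hence $B$ is a classical pseudodifferential operator of order $-2$, and its principal symbol is the Fourier transform of the leading term. The Fourier transform of $|\theta|$ is $-2\fp y^{-2}$, where $\fp$ denotes the finite part. So the principal symbol is real, and its restriction to $\CC$ is
\[
b(\xi)=-c\,\psi(0)\,\fp\!\int\frac{p(s)}{y_\xi(s)^2}\,ds .
\]
The finite part makes sense because the zeros of $y_\xi$ are simple. Since $J^*BJ$ is self-adjoint, we may replace $B$ by $(B+B^*)/2$.

Finally, let $\xi\in\CC^\circ$. We have $(y_u/y_\xi)'=\beta W/y_\xi^2$. This identity also holds in the sense of distributions, with a principal value on the left and a finite part on the right. The ratio $y_u/y_\xi$ tends to $0$ at $-\infty$ and to $1/\alpha$ at $+\infty$. Therefore
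\[
\int_\R b(\Phi_t\xi)\,dt=-c\,\psi(0)\,\fp\!\int_\R\frac{ds}{y_\xi(s)^2}=-\frac{c\,\psi(0)}{\alpha\beta W}.
\]
The right side is invariant under $F$, so it equals $\bar b$.
\end{proof}

\subsection{Proof of Theorem~\ref{th:weyl}}
Combine Proposition~\ref{prop:weyl} with Lemmas~\ref{lem:vol} and~\ref{lem:symbol}, and add the contributions of $\HH_1$ and $\HH_{-1}$. This gives
\[
x\,n_\pm(x,A_\varphi)\longrightarrow\frac h{4\pi^2}\bigl(|\varphi(0)+\varphi(\pi)|+|\varphi(0)-\varphi(\pi)|\bigr),
\]
which is equivalent to \eqref{eq:weyl}. Call the limit $\omega$. If $\omega>0$, then
\[
\log|\E e^{iz\Psi_\varphi}|=-\frac14\sum_j\log(1+4z^2\omega_j^2)
\sim-\frac12\int_0^\infty\log\Bigl(1+\frac{4z^2\omega^2}{x^2}\Bigr)dx=-\pi\omega|z| .
\]
This proves \eqref{eq:char}, and Fourier inversion gives a real-analytic density.

The fourth cumulant of $\Psi_\varphi$ is $48\sum\omega_j^4$. So $\Psi_\varphi$ is neither a point mass nor Gaussian unless $A_\varphi=0$. It remains to show that $A_\varphi=0$ forces $\kappa_\varphi=0$.

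Suppose that $A_\varphi=0$. By \eqref{eq:weyl}, $\varphi(0)=\varphi(\pi)=0$, so $\|K_k\|_\infty\le C2^{-k}$. Interpolation with \eqref{eq:Kk} shows that $K$ is H\"older continuous. Hence $u\mapsto K(u,\cdot)$ is H\"older continuous into $H^s$, for small $s>0$.

Let $\gamma_0$ be a shortest noncontractible closed geodesic, and $\ell$ its length. It is simple. Define the H\"older function $f(v)=\int_0^\ell K(\gamma_0(t),v)\,dt$, which has mean $2\kappa_\varphi\ell$. For any $\mu$ in the range of $J$, the function $K\mu$ is H\"older, has mean zero, and satisfies $[K\mu]=0$. By (F2) its integral over $\gamma_0$ vanishes, that is, $\langle\mu,f\rangle=0$. Since $\mu$ is arbitrary, $[f]=0$. Applying (F2) once more,
\[
\int_0^\ell f(\gamma_0(t))\,dt=2\kappa_\varphi\ell^2 .
\]
The left side is zero, because $\gamma_0$ does not cross itself. Thus $\kappa_\varphi=0$. \qed

\section{Surfaces of Constant Curvature}\label{sec:hyp}

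In this section $M$ is as in Theorem~\ref{th:hyp}, and $\varphi\equiv1$.

\subsection{The eigenvalues}
Recall the decomposition of the mean-zero part of $L^2(SM)$ into irreducible representations of $PSL_2(\R)$ \cite{GGP}. A function has \emph{weight} $n$ if $f\circ R_\theta=e^{in\theta}f$. Each eigenvalue $\lambda=\lambda_j$ gives one representation, with weights $n\in\mathbb Z$. For each $k\ge1$ there are representations with weights $n\ge k$, together with their conjugates, and for these we set $\lambda=-k(k-1)$. When $k\ge2$ there are $(2k-1)(g-1)$ of each kind, so $d_k$ in all. Each representation has an orthonormal basis of vectors $v_n$ of weight $n$ with
\[
Xv_n=x_nv_{n+1}-x_{n-1}v_{n-1},\qquad x_n=\tfrac12\sqrt{\lambda+n(n+1)} .
\]
The Fourier series of $|\sin\theta|$ gives $Gv_n=2\kappa(1-n^2)^{-1}v_n$ for even $n$, and $Gv_n=0$ for odd $n$.

\begin{proposition}\label{prop:casimir}
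The nonzero eigenvalues of $A$ are the numbers $2\kappa/\lambda_j$, $j\ge1$, and the numbers $-2\kappa/(k(k-1))$, $k=2,4,\dots$, the latter with multiplicity $d_k$.
\end{proposition}

\begin{proof}
The operator $A$ vanishes on $\HH_{-1}$, since $GF=G$. The operators $\Pi$, $P$ and $G$ preserve each representation. So the images of the representations in $\HH$ are mutually orthogonal and their closures are $A$-invariant. The classes $[v_n]$ with $n$ even span a dense subspace of $\HH_1$.

Fix a representation; conjugate ones give the same result. The relations $[Xv_{n+1}]=0$ read
\begin{equation}\label{eq:rec}
x_{n+1}[v_{n+2}]=x_n[v_n].
\end{equation}
If the lowest weight $k$ is odd, all even classes vanish, because $x_{k-1}=0$. In the remaining cases they are multiples of $[v]$, where $v=v_0$ or $v=v_k$. Put $\sigma^2=\|[v]\|^2$. We shall see that $\sigma^2>0$, so that $[v]$ is an eigenvector.

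Let $\mu=\Pi v$. For even $n$ let $w_n=|\langle\mu,v_n\rangle|^2$, with $w_n=0$ if the weight $n$ does not occur. At the weight of $v$ we have $w_n=\sigma^4$. By \eqref{eq:rec},
\begin{equation}\label{eq:w}
\bigl(\lambda+(n+1)(n+2)\bigr)w_{n+2}=\bigl(\lambda+n(n+1)\bigr)w_n .
\end{equation}
We claim that
\begin{equation}\label{eq:flux}
n(w_n+w_{-n})\longrightarrow4\sigma^2\qquad(n\to\infty,\ n\text{ even}).
\end{equation}

Suppose first that $\lambda=s(1-s)>0$, so that $0<\operatorname{Re}s<1$. Then $\langle v\circ\phi_t,v\rangle$ is the spherical function $\pi^{-1}\int_0^\pi(\cosh t+\sinh t\cos\theta)^{-s}d\theta$. As a function of $t$, the expression in parentheses is a translate of $\sin\theta\cosh t$. Hence
\[
\sigma^2=\frac1\pi\int_0^\pi\frac{d\theta}{\sin^s\theta}\int_\R\frac{dt}{\cosh^st}
=\frac{\Gamma(\frac s2)\Gamma(\frac{1-s}2)}{\Gamma(\frac{1+s}2)\Gamma(1-\frac s2)}\ne0 .
\]
By \eqref{eq:w},
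\[
\frac{w_{2j+2}}{w_{2j}}=\frac{(j+\frac s2)(j+\frac{1-s}2)}{(j+\frac{1+s}2)(j+1-\frac s2)} .
\]
So $w_{-2j}=w_{2j}\sim\sigma^2/j$, which gives \eqref{eq:flux}.

For lowest weight $k$ we have $\langle v\circ\phi_t,v\rangle=\cosh^{-2k}(t/2)$, and therefore
\[
\sigma^2=\frac{2\sqrt\pi\,\Gamma(k)}{\Gamma(k+\frac12)},\qquad
\frac{w_{k+2j+2}}{w_{k+2j}}=\frac{(j+k)(j+\frac12)}{(j+k+\frac12)(j+1)} .
\]
So $w_{k+2j}\sim2\sigma^2/j$, which again gives \eqref{eq:flux}.

Since $w_n=O(1/|n|)$, the function $G\mu$ lies in $H^1$. Thus $\langle K\mu,\mu\rangle=\langle PG\mu,\mu\rangle=\langle G\mu,\mu\rangle$. Rewrite \eqref{eq:w} as
\[
\lambda\,\frac{w_n-w_{n+2}}{n+1}=(n+2)w_{n+2}-nw_n .
\]
The right side telescopes. Summing over even $n$ and using \eqref{eq:flux},
\[
(A[v],[v])_\HH=\kappa\sum_n\frac{w_n}{1-n^2}=\frac\kappa2\sum_n\frac{w_n-w_{n+2}}{n+1}=\frac{2\kappa}\lambda\,\sigma^2 .\qedhere
\]
\end{proof}

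\subsection{Proof of Theorem~\ref{th:hyp}}
We first compute the mean $m$. A crossing at times $(s,s+\tau)$ occurs when $\gamma(s)$ is the initial vector of a geodesic loop of length $\tau$ with a corner. Sort the loops by their conjugacy classes in $\pi_1(M)$.

Consider a nontrivial class of translation length $\ell$, whose primitive root has length $\ell_0$. Its loops are parametrized by their base points in a hyperbolic cylinder with metric $dr^2+\cosh^2r\,dy^2$, where $y\in\R/\ell_0\mathbb Z$. Let the loop at $(r,y)$ have length $\tau$ and make the angle $\alpha$ with the $r$-direction. The trigonometry of a Lambert quadrilateral gives
\[
\sinh\tfrac\tau2=\cosh r\,\sinh\tfrac\ell2,\qquad\sin\alpha=\cosh\tfrac\ell2\big/\cosh\tfrac\tau2 .
\]
The initial vectors of these loops form a surface in $SM$. The expected number of passages through it per unit time is the flux of $\nu$. The flux density is $c=\kappa/2$ times the absolute value of the differential of the Liouville $1$-form.

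On this surface the coefficients of the Liouville form depend only on $r$, and the coefficient of $dy$ is $\cosh r\sin\alpha=\coth\frac\ell2\tanh\frac\tau2$. Differentiate in $\tau$ and count both signs of $r$. We obtain
\[
\E N(T)=\int_0^T(T-\tau)\rho(\tau)\,d\tau,\qquad
\rho(\tau)=\frac{\kappa}{2\cosh^2(\tau/2)}\sum_{\ell<\tau}\ell_0\coth\frac\ell2,
\]
where the sum is over nontrivial conjugacy classes.

By Theorem~\ref{th:limit}, $\E N(T)=\kappa T^2+mT+o(T)$. Taking Laplace transforms gives
\[
\int_0^\infty e^{-z\tau}\rho(\tau)\,d\tau=\frac{2\kappa}z+m+o(1)\qquad(z\downarrow0).
\]
A single class contributes to this integral
\[
\frac\kappa2\,\ell_0\coth\frac\ell2\int_\ell^\infty\frac{e^{-z\tau}\,d\tau}{\cosh^2(\tau/2)}
=\frac{2\kappa}{1+z}\,\frac{\ell_0e^{-z\ell}}{e^\ell-1}+O(\ell_0e^{-2\ell}),
\]
uniformly for $0\le z\le1$. Each error term vanishes at $z=0$, and $\sum\ell_0e^{-2\ell}<\infty$. So the total error tends to zero with $z$. Moreover,
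\[
\sum\frac{\ell_0e^{-z\ell}}{e^\ell-1}=\frac{Z_M'}{Z_M}(1+z)=\frac1z+\frac{Z_M''(1)}{2Z_M'(1)}+O(z).
\]
Hence $m=\kappa(Z_M''(1)/Z_M'(1)-2)$. Together with Proposition~\ref{prop:casimir}, this proves the formula for $\Psi$.

The variance of $\Psi$ is $2\sum\omega_j^2$. So \eqref{eq:var} follows from
\[
\sum_{k\text{ even}}\frac{2k-1}{k^2(k-1)^2}=\sum_{k\text{ even}}\Bigl(\frac1{(k-1)^2}-\frac1{k^2}\Bigr)=\frac{\pi^2}{12}.
\]

Finally, the law of $\Psi$ determines the nonzero $\omega_j$ with their multiplicities, through the poles and residues of the logarithmic derivative of its characteristic function. The least $\omega_j$ is $-\kappa$, and the positive ones then give the $\lambda_j$. Conversely, the $\lambda_j$ determine $g$ and $Z_M$, by the Selberg trace formula. \qed

\subsection{Proof of Theorem~\ref{th:closed}}\label{ssec:closed}
We may take the closed geodesics to be oriented. The number of primitive ones of length at most $L$ is asymptotic to $e^L/L$. Fix a small $\varepsilon>0$, and first choose $\gamma$ uniformly among those with $T<\ell\le T+\varepsilon$. Below, $C$ does not depend on $\varepsilon$.

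We use the central limit theorem for closed orbits \cite[Theorem 1.1]{CS}, which extends an earlier theorem of Lalley. Since $\nu$ is the measure of maximal entropy, it says that for smooth $f$ of mean zero, $T^{-1/2}\int_\gamma f$ has the same limit law as $I_T(f)$ has under $\nu$.

Couple $\gamma$ with a vector $u\in SM$ as follows. Pick a uniform point $\gamma(t_0)$ on the orbit. Move it a uniform amount in $(-\varepsilon,\varepsilon)$ along the stable horocycle, and then a uniform amount in $(-\varepsilon e^{-T},\varepsilon e^{-T})$ along the unstable horocycle. The resulting vector satisfies
\begin{equation}\label{eq:shadow}
d(\phi_tu,\gamma(t_0+t))\le C\varepsilon(e^{-t}+e^{t-T})\qquad(0\le t\le T).
\end{equation}

The vector $u$ determines all the choices made. Indeed, for a lift $\tilde u$ there is only one deck transformation carrying $\tilde u$ to within $C\varepsilon$ of $\phi_T\tilde u$. Its axis is the lift of $\gamma$. The three displacement parameters are injective coordinates on an open subset of $PSL_2(\R)$, and in them Haar measure is a constant multiple of Lebesgue measure. Thus the geodesics $\gamma$, whose number is $\asymp\varepsilon e^T/T$, give disjoint sets of measure $\asymp\varepsilon^2Te^{-T}$. So for large $T$ the law of $u$ has density at most $C\varepsilon^{-3}$ with respect to $\nu$.

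Next we compare $N(\gamma)$ with the count $N(T)$ for $u$. Lift one period of $\gamma$ and the segment $\phi_{[0,T]}u$ to nearby segments $\sigma_0$ and $\sigma_1$ in the hyperbolic plane. Their endpoints are within $C\varepsilon$. Join them by a continuous family of geodesic segments $\sigma_x$, $0\le x\le1$, whose endpoints stay this close. Apart from crossings at endpoints, twice the self-intersection count of $\sigma_x$ is the number of deck transformations $\beta$ for which $\beta\sigma_x$ crosses $\sigma_x$ transversally.

For a given $\beta$, this condition can change with $x$ only when an endpoint of one segment lies on the other. In that case $\beta\sigma_0$ or $\beta^{-1}\sigma_0$ passes within $C\varepsilon$ of an endpoint of $\sigma_0$. The number of such $\beta$ is at most $C\varepsilon^{-1}$ times the time that $\gamma$ spends in a ball of radius $C\varepsilon$ in $M$. Apply the central limit theorem for closed orbits to finitely many bump functions. With probability tending to one, the time spent in every such ball is at most $C\varepsilon^2T$. Consequently, with probability tending to one,
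\begin{equation}\label{eq:compare}
\Bigl|\frac{N(\gamma)-\kappa\ell^2}\ell-Y_T(u)\Bigr|\le C\varepsilon .
\end{equation}

Take $q$ as in \eqref{eq:finite}, with $\eta=\varepsilon^5$. By the density bound and Markov's inequality, $Y_T(u)$ is within $\varepsilon$ of $q(I_T(e_1),\dots,I_T(e_r))$ outside an event of probability $C\varepsilon$. By \eqref{eq:shadow},
\[
I_T(e_i)(u)=T^{-1/2}\int_\gamma e_i+O(T^{-1/2}).
\]
So, by the Cram\'er--Wold device, the quadratic form has the same limit law under our coupling as under $\nu$. By \eqref{eq:finite}, that law is within $C\varepsilon$ of the law of $\Psi$ in the L\'evy metric. In view of \eqref{eq:compare}, the law of $(N(\gamma)-\kappa\ell^2)/\ell$ is within $C\varepsilon$ of that of $\Psi$ for all large $T$.

The uniform distribution on $\{\ell\le L\}$ is a mixture of the uniform distributions on such windows. Windows with bounded $T$ have vanishing weight as $L\to\infty$. Since $\varepsilon$ is arbitrary, the first assertion follows.

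For the second, fix $x\ge0$. The event $L-\ell\ge x$ has probability tending to $e^{-x}$. Conditionally on it, $\gamma$ is uniform on $\{\ell\le L-x\}$, so the first assertion still applies. Hence the pair $\bigl((N(\gamma)-\kappa\ell^2)/\ell,\ L-\ell\bigr)$ converges in law to an independent pair $(\Psi,\mathcal E)$. It remains to write
\[
\frac{N(\gamma)-\kappa L^2}L=\frac\ell L\cdot\frac{N(\gamma)-\kappa\ell^2}\ell-\kappa\,\frac{L+\ell}L\,(L-\ell).
\]
\qed

\end{document}
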